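\documentclass[a4paper,10pt,leqno]{amsart}
\usepackage{amssymb}
\newtheorem*{thma}{Theorem A}
\newtheorem*{thmb}{Theorem B}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{coro}[theo]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\D}{\Delta}
\newcommand{\ep}{\varepsilon}
\newcommand{\tor}{\operatorname{t}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\ddb}{\partial_z\partial_{\bar z}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\begin{document}
\title{K\"ahler-Einstein volume and torsion in homology}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be a compact K\"ahler-Einstein manifold of negative Ricci curvature, and let $v=K_X^n$. We prove that the torsion of $H_*(X,\Z)$ has order at most $\exp(C_nv^3\log^2 2v)$, the exponent $3$ being the same in all dimensions. The proof rests on a lower bound for Hodge norms in a Lefschetz pencil. For $H_1$ we obtain the optimal bound $\exp(C_nv)$. It holds for every variety of general type, and it extends to pairs carrying a K\"ahler-Einstein metric with mixed Poincar\'e and cone singularities, when the coefficients have bounded denominator.
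\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

Let $X$ be a connected complex projective manifold of dimension $n$, and let $\D=\sum a_i\D_i$ be a divisor with simple normal crossing support and $1/2\le a_i\le 1$. Put $X_0=X\setminus \operatorname{Supp}(\D)$. If $K_X+\D$ is ample, then $X_0$ has a canonical K\"ahler-Einstein metric of negative Ricci curvature. This is due to Aubin and Yau \cite{Aub,Yau} for $\D=0$, to R.~Kobayashi and Tian-Yau \cite{Kob,TY} for reduced $\D$, and to Guenancia \cite{Gue} in the mixed case. Up to a dimensional constant, its volume is $(K_X+\D)^n$.

These metrics generalize the hyperbolic metric of a Riemann surface, and one would like to know how much of the topology their volume controls. For sectional curvature in $[-1,0)$ the answer is known. The Betti numbers are at most linear in the volume by Gromov's theorem \cite{BGS85}. Bader, Gelander and Sauer \cite{BGS20} proved that, outside real dimension three, the same is true of
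\[\tor(X):=\sum_j\log\bigl|H_j(X,\Z)_{\rm tors}\bigr|.\]
Fraczyk, Hurtado and Raimbault \cite{FHR} treated arithmetic locally symmetric spaces.

A K\"ahler-Einstein metric comes with no bound on its sectional curvature. The Einstein equation alone does not bound the torsion either, as Dehn fillings of hyperbolic three-manifolds show. In the K\"ahler case, boundedness of canonically polarized manifolds gives some bound in terms of the volume, and the problem is to find its size. Our first result is the following.

\begin{thma}
Let $X$ be a compact K\"ahler-Einstein manifold of dimension $n$ with negative Ricci curvature, and let $v=K_X^n$. Then
\[\tor(X)\le C\,v^3\log^2(2v),\]
where $C$ depends only on $n$.
\end{thma}

It follows from a finer statement, Theorem \ref{main}, which holds for any projective manifold $X\subset\PP^N$. With $L=\mathcal O_X(1)$ and $V=(K_X+(n+2)L)^n$, the bound there is $V\log(2V)$ times a factor measuring how hard it is to write down equations for $X$. For example, fix $N$ and suppose that $X$ has integer equations whose number, degrees and numbers of digits are polynomial in $V$. Then $\tor(X)=O(V\log^2 2V)$.

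In degree one we determine the exact order of growth.

\begin{thmb}
There is a constant $C$ depending only on $n$ with the following properties.
\begin{enumerate}
\item[$(i)$] If $X$ is of general type, then $\log|H_1(X,\Z)_{\rm tors}|\le C\vol(K_X)$.
\item[$(ii)$] If $(X,\D)$ is as above, $K_X+\D$ is ample and $\ell\D$ is integral for an integer $\ell\ge1$, then
\[\log|H_1(X_0,\Z)_{\rm tors}|\le C\,\ell^n(K_X+\D)^n.\]
\end{enumerate}
In particular $\tor(X)\le 2C\vol(K_X)$ for surfaces of general type. For every $n\ge2$, linear growth is attained by a sequence of compact K\"ahler-Einstein manifolds.
\end{thmb}

Thus the analogue of the theorem of Bader, Gelander and Sauer holds for compact K\"ahler-Einstein surfaces. We do not prove a linear bound in all degrees when $n\ge3$.

The torsion of $H_1(X,\Z)$ has the same order as that of the N\'eron-Severi group. Explicit bounds for it were found by Kweon \cite{Kw1,Kw2}, and recently by Gu \cite{Gu}, who uses a Lefschetz fibration. Bounds in all degrees were given by Kweon and Venkatesh \cite{KV}. All of these are expressed through a projective embedding. Triangulating $X$ bounds $\tor(X)$ by a power of $v$ whose exponent grows with $n$. To our knowledge, neither an exponent independent of $n$ nor the linear bounds of Theorem B were known.

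\medskip
We now outline the proofs. The K\"ahler-Einstein metric enters only through its volume. The analysis is done on the base of a Lefschetz pencil, by comparing the Hodge metric with the Poincar\'e metric.

Section \ref{sec:prel} collects the tools, including two estimates for Hodge norms which do not depend on the rank. In section \ref{sec:van} we reduce the problem to a lower bound for the Hodge norms of vectors in the lattice dual to the vanishing cycles. The main result is stated in section \ref{sec:main} and proved in section \ref{sec:proof}. A short lattice vector has zero intersection with a nearby vanishing cycle, so it extends across the corresponding critical value. A negative power of its norm is superharmonic, so it stays short while it is being extended. A very short vector is therefore monodromy invariant, hence zero. This use of the Schwarz lemma together with integrality goes back to Deligne's finiteness theorem \cite{Del}. Here we have to control the loss caused by clusters of critical values. In the bound for $\tor(X)$ this loss is only a \emph{double} logarithm of their separation, which is small enough to be estimated by real algebraic geometry.

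Section \ref{sec:one} proves Theorem B by an independent argument. As in Kweon's work, we count components of a parameter space. Ours consists of $2\times2$ matrices of rank one, and it is cut out by quadrics in $O(v)$ variables.

\section{Preliminaries}\label{sec:prel}

\subsection{Notations and definitions}
For a finitely generated abelian group $G$ we put $\tor(G)=\log|G_{\rm tors}|$. Line bundles are written additively, and \emph{free} means globally generated. For $X\subset\PP^N$ smooth of dimension $n$ and $L=\mathcal O_X(1)$, we set
\[V(X)=(K_X+(n+2)L)^n.\]
The letter $C$ denotes constants which may change from line to line. They depend only on $n$, or on $N$ when an embedding in $\PP^N$ is given. Discs in $\CC$ are open, $B(z,\rho)$ has center $z$ and radius $\rho$, and $aB(z,\rho)=B(z,a\rho)$.

\subsection{Adjoint linear systems}\label{sec:adj}
Let $H$ be ample and free on a projective variety. A coherent sheaf $\mathcal F$ is $0$-regular if $H^i(\mathcal F(-iH))=0$ for $i>0$, and it is then globally generated \cite[\S1.8]{Laz}. On a smooth $X$, Kodaira vanishing thus shows that $K_X+A+nH$ is free for every ample $A$. Moreover $K_X+(n+2)H$ is very ample. In particular $V(X)\ge1$.

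If the sections of $M$ define a generically finite rational map, then
\begin{equation}\label{eq:h0}
h^0(X,M)\le \vol(M)+n\le (n+1)\vol(M).
\end{equation}
Indeed, the degree of the image is at least $\max(1,h^0(X,M)-n)$ and at most $\vol(M)$. We also need the following known results.

\begin{theo}\label{thm:eff}
There is an integer $m_n\ge1$, depending only on $n$, such that:
\begin{enumerate}
\item[$(i)$] \cite{HM,Tak,Tsu} If $X$ is smooth of general type, then $|mK_X|$ is birational for all $m\ge m_n$.
\item[$(ii)$] \cite{Kol,Fuj} If $(X,\D)$ is a projective log canonical pair and $L=\ell(K_X+\D)$ is an ample Cartier divisor for some integer $\ell\geq 1$, then $m_nL$ is free.
\end{enumerate}
\end{theo}

\subsection{Semialgebraic sets}

\begin{theo}[Basu, Pollack, Roy]\label{thm:bpr}
Let $d\ge2$. Let $\Sigma\subset\R^\nu$ be defined by a prenex first order formula with at most $c$ quantified variables. Assume that the formula involves at most $2^d$ polynomials, of degree at most $d$, with integer coefficients bounded by $2^d$. Then every connected component of $\Sigma$ contains a point of norm at most $\exp(d^{C\nu})$, where $C$ depends only on $c$.
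\end{theo}

This combines two results. Quantifier elimination \cite[Theorem 14.16]{BPR} describes $\Sigma$ by the signs of at most $2^{Cd\nu}$ integer polynomials of degree $d^{C}$ and bit size $d^{C\nu}$. By \cite{BR}, a ball of the stated radius meets every component of every sign condition on such polynomials.

\subsection{\textit{A priori} estimates for Hodge norms}
Consider a polarized variation of Hodge structure of weight $m\ge1$ on an open set $U\subset\CC$, with Hodge bundles $E^p$, $0\le p\le m$, and Hodge norm $\|\cdot\|$. Its flat connection is $\nabla+\theta\,dz+\theta^*d\bar z$, where $\nabla$ is the Chern connection of $\bigoplus E^p$ and $\theta(E^p)\subset E^{p-1}$. Flatness gives
\[\nabla_{\bar z}\theta=0,\qquad [\nabla_z,\nabla_{\bar z}]=\theta^*\theta-\theta\theta^*.\]

\begin{prop}\label{prop:hodge}
Let $w$ be a non-zero local flat section. Then:
\begin{enumerate}
\item[$(i)$] $\bigl|d\log\|w\|\bigr|\le (m+1)/\operatorname{dist}(z,\partial U)$;
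\item[$(ii)$] the function $\|w\|^{-2/m^2}$ is superharmonic.
\end{enumerate}
\end{prop}

Part $(i)$ is the Schwarz lemma of Griffiths and Schmid \cite{GS}; see \cite{Li} for related sharp comparisons. Part $(ii)$ is analogous to a known property of extremal length \cite{LS,Miy}. We give proofs because the constants must not depend on the rank.

\begin{proof}
Let $h=\|w\|^2$. Since $\nabla_zw=-\theta w$ and $\nabla_{\bar z}w=-\theta^*w$, we have
\begin{equation}\label{eq:dh}
\partial_zh=-2\la\theta w,w\ra,\qquad \ddb h=2\|\theta w\|^2+2\|\theta^*w\|^2.
\end{equation}

$(i)$ By scaling and \eqref{eq:dh}, it suffices to show that the operator norm of $\theta(0)$ is at most $(m+1)/2$ when $U$ contains the closed unit disc. Put
\[a_p=\|\theta|_{E^p}\|^2,\qquad c_p=p(m+1-p),\qquad \kappa=(1-|z|^2)^{-2},\]
with $a_0=a_{m+1}=0$. Let $M$ be the supremum of $a_p/(c_p\kappa)$ over the disc and over $1\le p\le m$. If $M>0$, it is attained for some $p$ at an interior point. Choose a local holomorphic section $v$ of $E^p$ such that $\|v\|=1$, $\nabla v=0$ and $\theta^*\theta v=a_pv$ at this point. The section $v'=\theta v$ is holomorphic. At the same point the curvature formula gives
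\begin{align*}
\ddb\log\|v'\|^2&\ge\frac{\|\theta^*v'\|^2-\|\theta v'\|^2}{\|v'\|^2}\ge a_p-a_{p-1},\\
\ddb\log\|v\|^2&=\|\theta^*v\|^2-\|\theta v\|^2\le a_{p+1}-a_p.
\end{align*}
The function $\|v'\|^2/(\kappa\|v\|^2)$ has a local maximum there, and $\ddb\log\kappa=2\kappa$. Hence
\[2\kappa\ge 2a_p-a_{p-1}-a_{p+1}\ge M\kappa\,(2c_p-c_{p-1}-c_{p+1})=2M\kappa.\]
So $M\le1$, and $a_p(0)\le c_p\le(m+1)^2/4$.

$(ii)$ Normalize $w$ so that $h=1$ at a given point, and put $a=\la\theta w,w\ra$ there. By \eqref{eq:dh},
\[\ddb\log h=2\|\theta w-aw\|^2+2\|\theta^*w-\bar aw\|^2.\]
Let $P$ act on $E^p$ by $p-m/2$. It is self-adjoint of norm at most $m/2$, and $\theta=\theta P-P\theta$. Therefore
\[a=\la Pw,\theta^*w-\bar aw\ra-\la\theta w-aw,Pw\ra.\]
It follows that $|\partial_z\log h|^2=4|a|^2\le m^2\,\ddb\log h$. This says that $h^{-1/m^2}$ is superharmonic.
\end{proof}

\section{From torsion to vanishing cycles}\label{sec:van}

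Let $X\subset\PP^N$ be smooth of pure dimension $n\ge2$. We say that two linear forms $l_0,l_1$ define a \emph{Lefschetz pencil} if:
\begin{itemize}
\item they are independent, and $\{l_0=0\}$ and $\{l_0=l_1=0\}$ are transverse to $X$;
\item the critical points of $l_1/l_0$ on $X\setminus\{l_0=0\}$ are non-degenerate and have distinct critical values.
\end{itemize}
A general pair of forms has these properties. Let $S\subset\CC$ be the set of critical values.

Assume that $X$ is connected. We recall the classical theory from \cite[Chapters 2 and 3]{Voi}. Let $Y$ be a smooth member of the pencil. The map $H_j(Y,\Z)\to H_j(X,\Z)$ is bijective for $j<n-1$. For $j=n-1$ it is onto, and its kernel is generated by the vanishing cycles. Let $\Lambda$ be the image of this kernel in $\Gamma=H_{n-1}(Y,\Z)/{\rm tors}$.

The intersection form $Q$ is non-degenerate on $\Lambda_\R$. As $Y$ moves, $\Lambda_\R$ forms a variation of Hodge structure of weight $m=n-1$ on $\CC\setminus S$, polarized by $\pm Q$. The form $Q$ and the Hodge scalar product differ by the Weil operator, which is an isometry. The monodromy around a point of $S$ with vanishing cycle $\delta\in\Lambda$ is
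\begin{equation}\label{eq:pl}
Tw=w\pm Q(w,\delta)\,\delta.
\end{equation}
We will work with the local system of lattices
\[\Lambda^\vee=\{w\in\Lambda_\R;\ Q(w,\Lambda)\subset\Z\}.\]

\begin{prop}\label{prop:red}
Put $V=V(X)$. Then $V(Y)\le V$ and $\#S\le V$. Suppose that, over some point of $\CC\setminus S$, every non-zero vector of $\Lambda^\vee$ has Hodge norm at least $\mu$, where $0<\mu\le1$. Then
\[\tor(X)\le 2\tor(Y)+2V\log(\sqrt V/\mu).\]
\end{prop}

\begin{proof}
Since $K_X+(n+1)L$ is nef, adjunction gives
\[V(Y)=(K_X+(n+2)L)^{n-1}\cdot L\le V.\]
The critical points form the locus where the $1$-jets of $l_0$ and $l_1$ are dependent, so $\#S\le c_n(J^1L)$. The bundle $J^1L$ is globally generated. Positivity of its Schur classes \cite[Chapter 12]{Ful} gives
\[c_n(J^1L)\le c_1(J^1L)^n=(K_X+(n+1)L)^n\le V.\]
In particular the rank $r$ of $\Lambda$ is at most $V$.

By Poincar\'e duality, $\tor(X)=2\sum_{j\le n-1}\tor(H_j(X,\Z))$. The exact sequence
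\[H_{n-1}(Y,\Z)_{\rm tors}\to H_{n-1}(X,\Z)\to\Gamma/\Lambda\to0\]
then yields $\tor(X)\le2\tor(Y)+2\tor(\Gamma/\Lambda)$. The torsion of $\Gamma/\Lambda$ is $\Lambda'/\Lambda$, where $\Lambda'=\Gamma\cap\Lambda_\R$.

We may assume $r\ge1$. We compute covolumes with the Hodge norm. The square of the covolume of a lattice in $\Lambda_\R$ is the absolute value of its discriminant for $Q$. As $Q$ is integral on $\Lambda'$, this lattice has covolume at least $1$. Therefore
\[|\Lambda'/\Lambda|\le\operatorname{covol}(\Lambda)=\operatorname{covol}(\Lambda^\vee)^{-1}\le(\sqrt r/\mu)^r,\]
the last inequality being Minkowski's theorem.
\end{proof}

\section{Statement of the main result}\label{sec:main}

We measure the size of a system of equations by two numbers. Write $x=(x_0,\dots,x_N)$ and $y=(y_1,\dots,y_\nu)$.

\begin{defi}
Let $\nu\ge0$ and $d\ge2$. Consider at most $2^d$ polynomials $f_\alpha\in\Z[x,y]$, homogeneous in $x$, of total degree at most $d$ and with coefficients bounded by $2^d$. For $y\in\CC^\nu$, let $X_y\subset\PP^N$ be the scheme they define. We say that $X\subset\PP^N$ has \emph{complexity at most $(\nu,d)$} if, for some such system and some $y$, the scheme $X_y$ is smooth of pure dimension and $X$ is one of its connected components.
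\end{defi}

No condition is imposed on the point $y$, nor on the other fibers.

\begin{theo}\label{main}
Let $X\subset\PP^N$ be a connected projective manifold of complexity at most $(\nu,d)$, and let $V=V(X)$. Then
\[\tor(X)\le C\,(\nu+1)\log d\cdot V\log(2V),\]
where $C$ depends only on $N$.
\end{theo}

The example in the introduction is the case $\nu=0$, with $d$ polynomial in $V$. For an arbitrary manifold we obtain the following.

\begin{coro}\label{cor}
Every connected projective manifold $X$ of dimension $n$, in any projective embedding, satisfies $\tor(X)\le CV^3\log^2(2V)$, where $V=V(X)$ and $C$ depends only on $n$.
\end{coro}

\begin{proof}
After a general projection or a linear inclusion, we may assume $N=2n+1$. This does not change $V$. View $\mathcal F=\mathcal O_X(K_X+(n+1)L)$ as a sheaf on $\PP^N$. It is $0$-regular by Kodaira vanishing, so the kernel of its evaluation map is $1$-regular. This gives a presentation
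\[\mathcal O(-1)^{q}\longrightarrow\mathcal O^{p}\longrightarrow\mathcal F\longrightarrow0,\]
with $p=h^0(\mathcal F)$ and $q\le(N+1)p$. By \eqref{eq:h0} applied to $K_X+(n+2)L$, we have $p\le V+n$.

As $\mathcal F$ is a line bundle on $X$, its Fitting ideal is the ideal sheaf of $X$. So $X$ is the scheme defined by the $p\times p$ minors of a $p\times q$ matrix of linear forms. Take the $(N+1)pq$ coefficients of this matrix as parameters $y$. There are at most $2^q$ minors. They have total degree $2p$, and their non-zero coefficients are $\pm1$. Hence $X$ has complexity at most $(CV^2,CV)$, and Theorem \ref{main} applies.
\end{proof}

\begin{proof}[Proof of Theorem A]
The bundle $K_X$ is ample, so $m_nK_X$ is free by Theorem \ref{thm:eff}. Then $L=(1+(n+2)m_n)K_X$ is very ample. For this embedding $V(X)$ is a dimensional constant times $K_X^n$, and Corollary \ref{cor} concludes.
\end{proof}

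\section{Proof of the main result}\label{sec:proof}

We first deform $X$ so that the critical values of a pencil are not too close to each other. We then bound the Hodge norms on $\Lambda^\vee$ from below. Throughout, $n=\dim X\ge2$ and $m=n-1$.

\subsection{The deformation process}

\begin{prop}\label{prop:def}
Let $X$ be as in Theorem \ref{main}. There is a manifold $X'\subset\PP^N$ diffeomorphic to $X$, of complexity at most $(\nu,d)$ and with $V(X')=V(X)$, which has a Lefschetz pencil such that
\begin{equation}\label{eq:sep}
S\subset\{|z|\le1/2\},\qquad |s-s'|\ge e^{-\lambda}\quad\text{for distinct } s,s'\in S,
\end{equation}
for some $\lambda$ with $2\le\lambda\le d^{C(\nu+1)}$. One smooth member of this pencil has complexity at most $(\nu+N+1,d+1)$.
\end{prop}

\begin{proof}
Consider tuples $(y,e,l_0,l_1,R)$, where $y\in\CC^\nu$, $e\in\CC^{N+1}\setminus\{0\}$, the $l_i$ are linear forms and $R\ge2$ is real. Let $\Sigma$ be the set of those satisfying:
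\begin{enumerate}
\item[$(a)$] $X_y$ is smooth of pure dimension $n$ and contains the point $[e]$;
\item[$(b)$] $l_0,l_1$ define a Lefschetz pencil on $X_y$;
\item[$(c)$] its critical values have modulus at most $R$ and mutual distances at least $1/R$.
\end{enumerate}

These conditions can be written with at most $C$ quantified real variables. Smoothness in $(a)$ means two things at each non-zero point of the affine cone: the differentials of the $f_\alpha$ span a space of dimension $N-n$, and each vector in their common kernel is a limit of rescaled secants of the cone through this point. Conditions $(b)$ and $(c)$ involve one or two points of $X_y$, together with the first two derivatives of $N-n$ of the $f_\alpha$ at each of them. The choice of these equations is a finite disjunction and needs no quantifier. After separating real and imaginary parts, we get at most $2^{Cd}$ polynomials, of degree at most $Cd$, with coefficients bounded by $2^{Cd}$. By Theorem \ref{thm:bpr}, each component of $\Sigma$ has a point with $\log R\le d^{C(\nu+1)}$.

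To a point of $\Sigma$, attach the component of $X_y$ through $[e]$. We claim that its diffeomorphism type and its invariant $V$ are locally constant on $\Sigma$.

Fix a point of $\Sigma$ and a tubular neighborhood of $X_y$, with retraction $\pi$. For a nearby point $(y',e',\dots)\in\Sigma$, the manifold $X_{y'}$ lies in this neighborhood. Near any point of $X_y$, some $N-n$ of the $f_\alpha(\cdot,y)$ have independent differentials. By the implicit function theorem, the corresponding $f_\alpha(\cdot,y')$ cut out a $C^1$-small graph over a piece of $X_y$, and this graph contains the part of $X_{y'}$ above that piece. So $\pi:X_{y'}\to X_y$ is an injective immersion between compact manifolds of the same dimension. It therefore maps the component through $[e']$ diffeomorphically onto the component through $[e]$. Being $C^1$-close to the inclusion, it preserves the hyperplane class and the first Chern class. This proves the claim.

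The manifold $X$ is attached to some point of $\Sigma$. In the same component choose a point with $\log R\le d^{C(\nu+1)}$, and let $X'$ be the manifold attached to it. Dividing $l_1$ by $2R$ gives \eqref{eq:sep} with $\lambda=\log(2R^2)$. For the last assertion, add the equation $l_0=0$ and regard its coefficients as new parameters.
\end{proof}

\subsection{Establishing estimates for lattice vectors}

The aim of this subsection is the following estimate.

\begin{prop}\label{prop:sys}
Consider a Lefschetz pencil with $k\ge1$ critical values, satisfying \eqref{eq:sep} for some $\lambda\ge2$. Over the point $z=5/2$, every non-zero $w\in\Lambda^\vee$ satisfies
\[\|w\|\ge\lambda^{-C\log(2k)},\]
where $C$ depends only on $n$.
\end{prop}

By a \emph{section on} an open set $\Omega$ we mean a single-valued flat section of $\Lambda^\vee$ over $\Omega\setminus S$. We write $\|w\|_\Omega$ for the supremum of its norm. Two sections on a connected open set coincide as soon as they agree at one point. A section on a disc extends to a larger concentric disc if it is invariant under the local monodromy at each point of $S$ on the boundary circle.

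\subsubsection{Propagation of smallness}
The next two lemmas only use Proposition \ref{prop:hodge}$(ii)$ and the fact that $S$ is closed and discrete. They therefore also hold for the pull-back of $\Lambda^\vee$ by a map $\zeta\mapsto c+e^\zeta$.

\begin{lemm}\label{lem:two}
Let $D$ be a disc of radius $R$, and let $b_0,b_1$ be discs of radius $\eta$ with $2b_0,2b_1\subset D$. Every section $w$ on $D$ satisfies
\[\|w\|_{b_1}\le(4R/\eta)^{2m^2}\|w\|_{b_0}.\]
\end{lemm}

\begin{proof}
We may assume that $w\neq0$ and that $D$ is the unit disc. The function $u=\|w\|^{-2/m^2}$ is positive and superharmonic outside a finite set. Let $a$ be the center of $b_0$, and consider the Green function
\[G(z)=\log\frac{|1-\bar az|}{|z-a|}=\frac12\log\Bigl(1+\frac{(1-|a|^2)(1-|z|^2)}{|z-a|^2}\Bigr).\]
We have $G\le2/\eta$ on $D\setminus b_0$, and $G\ge\frac12\log(1+\eta^2/4)\ge\eta^2/16$ on $b_1$. As $u$ is bounded below, the finite set does not affect the minimum principle. Hence $u\ge\frac\eta2G\inf_{b_0}u$ on $D\setminus b_0$. Thus $\inf_{b_1}u\ge\frac{\eta^3}{32}\inf_{b_0}u$, which implies the claim.
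\end{proof}

\begin{lemm}\label{lem:prop}
Let $D$ be a disc of radius $R$, and let $\eta,\ep>0$. Assume that, for every disc $b\subset D$ of radius $\eta$, every section on $b$ of norm at most $\ep$ extends to $4b$. Let $b_0$ have radius $\eta$, with $2b_0\subset D$. Then every section $w$ on $2b_0$ with $\|w\|_{b_0}\le\ep\,(4R/\eta)^{-2m^2}$ extends to $D$.
\end{lemm}

\begin{proof}
Interpolating centers and radii linearly gives increasing discs $D_t$, $0\le t\le1$, with $D_0=2b_0$ and $D_1=D$. The set of $t$ such that $w$ extends to $D_t$ is a closed interval containing $0$. Let $t$ belong to it, and let $x\in\partial D_t$. Take the disc $b$ of radius $\eta$ such that $2b\subset D_t$ and $x\in\partial(2b)$. By Lemma \ref{lem:two} we have $\|w\|_b\le\ep$, so $w|_b$ extends to $4b$. This extension agrees with $w$ on the convex set $4b\cap D_t$, and $x\in4b$. Hence $w$ is invariant at each point of $S\cap\partial D_t$, and it extends to a neighborhood of $\overline{D_t}$. The interval is therefore open in $[0,1]$.
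\end{proof}

\subsubsection{Crossing a cluster of critical values}
We proceed by halving the number of critical values in the cluster. This is the source of the factor $\log(2k)$ in Proposition \ref{prop:sys}.

\begin{lemm}\label{lem:cluster}
There is $C_1$, depending only on $n$, such that the following holds for all integers $j\ge0$, with $\ep_j=\frac12e^{-\pi n}\lambda^{-C_1j}$. Let $B$ be a disc of radius at most $1$ with $\#(S\cap1000B)\le2^j$. Then every section $w$ on $B$ with $\|w\|_B\le\ep_j$ extends to $10B$.
\end{lemm}

\begin{proof}
Translate and dilate so that $B$ is the unit disc. Distinct points of $S$ are still at distance at least $e^{-\lambda}$. We argue by induction on $j$.

\medskip\noindent\textbf{Step 1: A single critical value.}
Let $j=0$. We may assume that there is a point $s\in S\cap10B$. Choose $z\in B\setminus\{s\}$, and consider the circle through $z$ centered at $s$. Each of its points is at distance $|z-s|$ from $S$. By Proposition \ref{prop:hodge}$(i)$, the monodromy $T$ along this circle has operator norm at most $e^{2\pi n}$ over $z$. By \eqref{eq:pl},
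\[\|\delta\|^2=\|T-1\|\le2e^{2\pi n}.\]
Hence $|Q(w,\delta)|\le\ep_0\sqrt2\,e^{\pi n}<1$. This number is an integer, so it vanishes. Thus $Tw=w$, and $w$ extends to $10B$.

\medskip\noindent\textbf{Step 2: Locating the heavy cluster.}
Let $j\ge1$. We may assume that $S'=S\cap1000B$ has more than $2^{j-1}$ points. Among the subsets of $S'$ with more than $2^{j-1}$ points, choose one, $S''$, of smallest diameter $r_0$. Then $r_0\ge e^{-\lambda}$. Fix $c\in S''$, and put $\eta=10^{-4}$.

Suppose that a disc $B(z,\rho)\subset1000B$ contains more than $2^{j-1}$ points of $S$. Then $r_0\le2\rho$, and the disc meets $S''$. So $\max(r_0,|z-c|)\le3\rho$. It follows that the induction hypothesis applies to every disc $B(z,\sigma)$ with
\begin{equation}\label{eq:light}
|z|\le200,\qquad \sigma\le\eta\max(r_0,|z-c|).
\end{equation}
Indeed, such a disc has $\sigma\le1/5$ and $B(z,1000\sigma)\subset1000B$, while $3000\sigma<\max(r_0,|z-c|)$.

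If $r_0\ge1$ or $|c|>11$, all discs of radius $\eta$ in $10B$ satisfy \eqref{eq:light}. Lemma \ref{lem:prop} then extends $w$ to $10B$, provided $C_1$ is large. From now on we assume $r_0<1$ and $|c|\le11$.

\medskip\noindent\textbf{Step 3: Reaching the cluster.}
We do not yet know that $w$ is single-valued around $c$, so we use the map $\phi(\zeta)=c+e^\zeta$. Let $D=B(-\lambda-5,\lambda+10)$ in the $\zeta$-plane. This disc contains the rectangle
\[\{-\lambda-1\le\operatorname{Re}\zeta\le4,\ |\operatorname{Im}\zeta|\le4\},\]
and $|\phi|\le11+e^5<200$ on $D$.

For $b=B(\zeta,\eta)\subset D$, put $b'=B(\phi(\zeta),\eta|e^\zeta|/2)$. The map $\phi$ is injective on $4b$, and we have $b'\subset\phi(b)$ and $\phi(4b)\subset10b'$. The disc $b'$ satisfies \eqref{eq:light}. So the pulled-back local system satisfies the hypothesis of Lemma \ref{lem:prop} on $D$, with $\ep=\ep_{j-1}$.

Choose $z_0$ with $|z_0|\le1/2$ and $|z_0-c|\ge1/2$. Write $z_0=\phi(\zeta_0)$ with $|\operatorname{Im}\zeta_0|\le\pi$, and let $b_0=B(\zeta_0,\eta)$. Then $2b_0\subset D$ and $\phi(2b_0)\subset B$. If $C_1$ is large, $\phi^*w$ extends from $2b_0$ to a section $\tilde w$ on $D$. On $b_1=B(\log r_0,\eta)$, Lemma \ref{lem:two} gives
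\[\|\tilde w\|_{b_1}\le\lambda^{C}\ep_j=\lambda^{C-C_1}\ep_{j-1},\]
where $C$ depends only on $n$.

Push $\tilde w|_{b_1}$ down to a section $w'$ on $b_1'=B(c+r_0,\eta r_0/2)$. All discs of radius $\eta r_0/4$ in $B(c,2r_0)$ satisfy \eqref{eq:light}, and the ratio of these two radii is an absolute constant. For $C_1$ large, Lemma \ref{lem:prop} thus extends $w'$ to $B(c,2r_0)$.

\medskip\noindent\textbf{Step 4: Conclusion.}
Let $R\in[2r_0,21]$ be maximal such that $w'$ extends to $B(c,R)$. The sections $\phi^*w'$ and $\tilde w$ agree near $\log r_0$, hence on the convex set $D\cap\{\operatorname{Re}\zeta<\log R\}$. Each point of the circle $|z-c|=R$ has a preimage in $D$, around which $\tilde w$ is single-valued. So $w'$ extends to a larger disc, and this forces $R=21$.

In particular $w'=w$ near $z_0$. Since $10B\subset B(c,21)$, the section $w'$ is the required extension. The conditions imposed on $C_1$ depend only on $n$.
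\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:sys}]
Let $B=B(5/2,1)$ and $j=\lceil\log_2k\rceil$. The disc $B$ is at distance at least $1$ from $S$. So $w$ defines a section on $B$, and $\|w\|_B\le e^n\|w(5/2)\|$ by Proposition \ref{prop:hodge}$(i)$.

If $\|w(5/2)\|\le e^{-n}\ep_j$, then Lemma \ref{lem:cluster} extends $w$ to $10B$, which contains $S$. So $w$ is invariant under the whole monodromy group. By \eqref{eq:pl} it is orthogonal to $\Lambda$, hence zero. Every non-zero vector thus has norm at least $e^{-n}\ep_j\ge\lambda^{-C\log(2k)}$.
\end{proof}

\subsection{End of the proof}
We prove Theorem \ref{main} by induction on $n$. Curves have no torsion. For $n\ge2$, take $X'$ and its pencil from Proposition \ref{prop:def}, and let $Y$ be the smooth member given there. By Proposition \ref{prop:sys}, we may use $\mu=\lambda^{-C\log(2V)}$ in Proposition \ref{prop:red}. This is also allowed when $S$ is empty, since then $\Lambda=0$. As $\log\lambda\le C(\nu+1)\log d$, we obtain
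\[\tor(X)=\tor(X')\le2\tor(Y)+C(\nu+1)\log d\cdot V\log(2V).\]
The manifold $Y$ is connected, of complexity at most $(\nu+N+1,d+1)$, and $V(Y)\le V$. The induction hypothesis bounds $\tor(Y)$ by a term of the same form. \qed

\subsection{Remarks}
The factor $v^2$ which separates Theorem A from a nearly linear bound comes entirely from the number of parameters in Corollary \ref{cor}. We do not know whether $\tor(X)\le Cv$ when $n\ge3$. Nor do we treat the higher homology of $X_0$ when $\D\ne0$, where the Hodge structures are mixed.

\section{An optimal bound in degree one}\label{sec:one}

We now prove Theorem B, and may assume $n\ge2$. By universal coefficients, $H_1$ and $H^2$ have isomorphic torsion. The following lemma counts the ways of splitting a line bundle into two mobile parts.

\begin{lemm}\label{lem:rank}
Let $\pi:X\to Z$ be a birational morphism onto a normal projective variety, and let $X^\circ\subset X$ be the open set where it is an isomorphism. Let $E$ be a line bundle on $X$. Consider the line bundles $A$ such that $A$ and $E-A$ are generated over $X^\circ$ by their sections on $X$. The classes $c_1(A)|_{X^\circ}\in H^2(X^\circ,\Z)$ take at most $16^{\,h^0(X,E)}$ values.
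\end{lemm}

\begin{proof}
Put $W=H^0(X,E)$ and
\[\mathcal M=\{(\sigma_{ij})\in W^{2\times2};\ \sigma_{11}\sigma_{22}=\sigma_{12}\sigma_{21}\}.\]
This set is cut out by quadrics in $4\dim W$ variables. By B\'ezout's inequality \cite[\S12.3]{Ful}, it has at most $2^{4\dim W}$ irreducible components.

Identify $X^\circ$ with an open subset of $Z$, whose complement has codimension at least two. Let $\mathcal M^\circ\subset\mathcal M$ be the set of matrices whose zero locus in $X^\circ$ has codimension at least two. It is open in $\mathcal M$, by semicontinuity of fiber dimension for the closed set
\[\{(z,\sigma)\in Z\times\mathcal M;\ z\notin X^\circ\text{ or }\sigma(z)=0\},\]
which is proper over $\mathcal M$. So $\mathcal M^\circ$ also has at most $16^{\dim W}$ irreducible components.

Given $A$, choose general sections $a_1,a_2$ of $A$ and $b_1,b_2$ of $E-A$. Then $\sigma=(a_ib_j)$ belongs to $\mathcal M^\circ$. Where $\sigma\ne0$, the image of $\sigma:\mathcal O^{\oplus2}\to E^{\oplus2}$ is a line bundle isomorphic to $E-A$.

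Suppose that $A$ and $A'$ give matrices in the same irreducible component of $\mathcal M^\circ$. Join them by a morphism $\mathcal C\to\mathcal M^\circ$ from a smooth connected curve. The image of the universal matrix is a line bundle on the open subset of $X^\circ\times\mathcal C$ where this matrix is non-zero. It extends to a line bundle on the smooth variety $X^\circ\times\mathcal C$. On the two given slices, the extension agrees with $E-A$ and $E-A'$ outside codimension two, hence everywhere. Therefore $c_1(A)=c_1(A')$ on $X^\circ$.
\end{proof}

\begin{proof}[Proof of Theorem B]\

\medskip\noindent\textbf{Step 1: Varieties of general type.}
Both $H_1(X,\Z)$ and $\vol(K_X)$ are birational invariants. We may thus assume that the moving part $H$ of $|m_nK_X|$ is free. Its Stein factorization is a birational morphism $\pi:X\to Z$, and $H=\pi^*H_Z$ with $H_Z$ ample and free.

Every torsion class in $H^2(X,\Z)$ is $c_1(\tau)$ for a numerically trivial line bundle $\tau$. The Kawamata-Viehweg theorem gives $R^i\pi_*(K_X\pm\tau)=0$ and $H^i(X,K_X\pm\tau+jH)=0$ for $i,j>0$. Hence the sheaves $\pi_*(K_X\pm\tau+(n+1)H)$ are $0$-regular for $H_Z$, and so globally generated. Lemma \ref{lem:rank} therefore applies to
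\[A=K_X+\tau+(n+1)H,\qquad E=2K_X+2(n+1)H.\]

The kernel of $H^2(X,\Z)\to H^2(X^\circ,\Z)$ is generated by the classes of $\pi$-exceptional divisors. A numerically trivial exceptional divisor is zero by the negativity lemma, so this kernel contains no non-zero torsion class. With $k=2+2(n+1)m_n$, we conclude from Theorem \ref{thm:eff}$(i)$ and \eqref{eq:h0} that
\[\tor(H^2(X,\Z))\le h^0(X,E)\log16\le h^0(X,kK_X)\log16\le C\vol(K_X).\]
For a surface, Poincar\'e duality gives $\tor(X)=2\tor(H_1(X,\Z))$.

\medskip\noindent\textbf{Step 2: Pairs.}
Put $\D_{\rm red}=\sum\D_i$, $L=\ell(K_X+\D)$ and $H=m_nL$. The bundle $H$ is ample and free.

The group $H^3(X,X_0;\Z)\simeq H_{2n-3}(\D_{\rm red},\Z)$ injects into the first integral cohomology group of the smooth locus of $\D_{\rm red}$, so it is torsion free. Every torsion class $\xi\in H^2(X_0,\Z)$ thus extends to $X$. A multiple of this extension is a combination of the classes of the $\D_i$. Hence $\xi=c_1(M)|_{X_0}$ for a line bundle $M\equiv\sum\alpha_i\D_i$ with $\alpha_i\in\Q$. Subtracting an integral combination of the $\D_i$, we arrange $0\le\alpha_i<1$.

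If $0\le\beta_i<1$ are rational, every $(K_X+\sum\beta_i\D_i)$-negative extremal ray is spanned by a curve on which this divisor has degree at least $-2n$ \cite{Kaw}. By the cone theorem, $K_X+\sum\beta_i\D_i+2nL$ is nef. By continuity this remains true for $0\le\beta_i\le1$. So the line bundles
\[P=K_X+M+(2n+1)L,\qquad P'=K_X+\D_{\rm red}-M+(2n+1)L\]
are ample. By section \ref{sec:adj}, the bundles $A=K_X+P+(n+1)H$ and $A'=K_X+P'+(n+1)H$ are ample and free. Their sum
\[E=4K_X+\D_{\rm red}+(4n+2)L+(2n+2)H\]
does not depend on $\xi$, whereas $c_1(A)$ determines $\xi$. Lemma \ref{lem:rank}, with $Z=X$, gives
\[\tor(H^2(X_0,\Z))\le h^0(X,E)\log16.\]
Since $a_i\ge1/2$, the divisor $4\D-\D_{\rm red}$ is effective. Thus $\vol(E)\le CL^n$, and \eqref{eq:h0} proves $(ii)$.

\medskip\noindent\textbf{Step 3: Optimality.}
Let $F_1$ be a hyperelliptic curve of genus $g\ge2$ with its hyperelliptic involution. Let $F_2$ be a curve of genus $3$ with a free involution. The quotient $X_g$ of $F_1\times F_2$ by the diagonal involution is smooth, with ample canonical bundle, $K_{X_g}^2=8(g-1)$ and $b_1(X_g)=4$.

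The group $\pi_1(X_g)$ surjects onto the orbifold fundamental group of $\PP^1$ with $2g+2$ points of order two, hence onto $(\Z/2)^{2g+1}$. It follows that
\[|H_1(X_g,\Z)_{\rm tors}|\ge2^{2g-3}=2^{K_{X_g}^2/4-1}.\]
Products with $n-2$ fixed curves of genus two give linear growth in every dimension $n\ge2$.
\end{proof}

For surfaces the constant is explicit. Let $X$ be minimal of general type with $K_X^2\ge5$. By Reider's theorem \cite{Rei}, $2K_X\pm\tau$ is free for every numerically trivial $\tau$, so we may take $E=4K_X$ in Lemma \ref{lem:rank}. Riemann-Roch and Noether's inequality then give
\[|H_1(X,\Z)_{\rm tors}|\le16^{\,6K_X^2+\chi(\mathcal O_X)}\le2^{\,26K_X^2+12}.\]

Some dependence on $\ell$ is necessary in $(ii)$. Take the product of $X_g$ with the pair formed by $\PP^1$ and four points of coefficient $\frac12+\ep$. Its volume tends to zero with $\ep$, while the torsion does not change.

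\end{document}
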